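\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,url}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lap}{\Delta}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}

\title{\bf Ricci flows that start from the Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\parskip=8pt

\begin{abstract}
A complete Ricci flow that starts from the Euclidean plane never moves. Without completeness this is false, because area can be drawn off through infinity. In this note we classify the flows that then appear. Each is determined by a shrinking family of homothetic ellipses, of translated parabolas, or of parallel strips and half-planes. Conversely, every such family with locally Lipschitz parameters comes from a smooth flow, provided that ellipses lose area at rate at least $4\pi$.
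\end{abstract}

\section{Introduction}

\subsection{Uniqueness and nonuniqueness for the flat plane}

Write $z=x+iy$. A family of metrics $g(t)=u|dz|^2$ on $\C$ is a Ricci flow exactly when $u$ solves the logarithmic fast diffusion equation
\begin{equation}\label{RF}
u_t=\lap\log u.
\end{equation}
The simplest initial condition is $u\equiv1$, and for complete flows the outcome is the expected one.

\begin{thm}[Chen \cite{chen}]
A smooth complete Ricci flow on $\C$ whose initial metric is Euclidean is static.
\end{thm}

More generally, every surface admits exactly one instantaneously complete Ricci flow, by work of Giesen--Topping \cite{GT} and Topping \cite{T15}.

Once completeness is dropped, uniqueness fails. For initial data of finite area, Daskalopoulos and del Pino \cite{DdP} found solutions losing area at any constant rate $\geq4\pi$. Solutions with prescribed flux at infinity were studied by V\'azquez, Esteban and Rodr\'iguez \cite{VER} in the radial case, and by Hui \cite{hui} without symmetry. The work closest to ours is that of Rodr\'iguez and V\'azquez \cite{RV}, who showed that in one space dimension even the datum $u\equiv1$ has infinitely many solutions.

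This leaves the problem of describing \emph{all} solutions in the plane with $u(0)\equiv1$, with no assumption of symmetry, growth or decay. We know of no earlier classification of this kind for a planar datum of infinite area. It costs little to let the initial data be attained weakly. So by a \emph{Ricci flow from the Euclidean plane} we mean a smooth solution $u:\C\times(0,T)\to(0,\infty)$ of \eqref{RF}, where $0<T\leq\infty$, such that $u(t)\to1$ in $L^1_{loc}$ as $t\downarrow0$.

\subsection{Suction from infinity - intuition behind the classification}

This section is heuristic, and is not used in the proofs. The potential
$$\psi(z,t):=-\int_0^t\log u(z,s)\,ds$$
is nonnegative and solves
\begin{equation}\label{pot}
\lap\psi=1-u=1-e^{-\psi_t}.
\end{equation}
If we look from far away, replacing $\psi$ by $\lambda^{-2}\psi(\lambda z,t)$ for large $\lambda$, then the right-hand side becomes $1-e^{-\lambda^2\psi_t}$. One therefore expects $\psi(t)$ to resemble a solution $h$ of the \emph{obstacle problem}
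\begin{equation}\label{obs}
h\geq0,\qquad\lap h=\one_{\{h>0\}}.
\end{equation}
The metric should be nearly Euclidean well inside the set $\{h=0\}$, and nearly collapsed well outside it. This set behaves like a bubble being squeezed in a Hele-Shaw cell, a problem whose link with \eqref{obs} is classical \cite{DF}.

Solutions of \eqref{obs} on the whole plane, called \emph{global solutions}, are very rigid. By a theorem of Sakai \cite{sakai}, their zero sets are bounded by conics. Our guiding principle is:
\begin{quote}\em
At each time, a Ricci flow from the Euclidean plane singles out one global solution of the obstacle problem, and these solutions together remember the whole flow.
\end{quote}
Rescaling alone cannot prove this, since it forgets, for example, the size and position of an ellipse. We will instead take the largest global solution lying below $\psi(t)$, and show that the error is at most logarithmic.

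\subsection{A precise classification}

We call a family of sets $E(t)\subset\C$, for $t\in[0,T)$, \emph{admissible} if after a time-independent rigid motion it has one of the following forms, with $\kappa,\sigma>0$ constant.
\begin{itemize}
\item[(E)] $E(t)=\{\kappa x^2+\kappa^{-1}y^2\leq A(t)/\pi\}$, where $A>0$ and $A(t)+4\pi t$ is nonincreasing.
\item[(P)] $E(t)=\{x\leq c(t)+\sigma^2-y^2/(4\sigma^2)\}$.
\item[(S)] $E(t)=\{-a(t)\leq x\leq b(t)\}$, where $a+b>0$.
\end{itemize}
The \emph{parameters} $A$, $c$, $a$, $b$ are required to be continuous nonincreasing functions from $[0,T)$ to $(-\infty,\infty]$ that equal $\infty$ at $t=0$. Thus $E(0)=\C$, and type (S) includes half-planes. Each of these sets $E$ is the zero set of a unique global solution $h_E$, which we write down in Appendix \ref{appA}.

\begin{thm}[Main Theorem]\label{main}
Let $0<T\leq\infty$.
\begin{enumerate}
\item For each Ricci flow $u$ from the Euclidean plane, defined for $t\in(0,T)$, there is a unique admissible family $E(t)$ such that for each $t$ we have $\psi(t)\geq h_{E(t)}$ and, as $|z|\to\infty$,
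$$\psi(z,t)=h_{E(t)}(z)+\begin{cases}O(\log|z|)&\text{if $E(t)$ is unbounded,}\\ o(\log|z|)&\text{if $E(t)$ is bounded.}\end{cases}$$
The area of $g(t)$ equals the Euclidean area $|E(t)|$. We call this family the \emph{shadow} of the flow.
\item Two Ricci flows from the Euclidean plane with the same shadow coincide.
\item Every admissible family whose parameters are locally Lipschitz where they are finite is the shadow of a Ricci flow that is smooth on $\C\times[0,T)$, with $u(0)\equiv1$.
\end{enumerate}
\end{thm}

One might have expected to be able to prescribe a flux at infinity freely in each direction. Instead, the only freedom is finitely many constants and at most two functions of time. For example, a flow whose area is finite for all $t>0$ is determined by its area function together with four real numbers, which give the centre and shape of an ellipse. The one-dimensional solutions of \cite{RV} are of type (S). To our knowledge, the flows of type (P) and the non-circular flows of type (E) are new.

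\begin{rmk}
Part 1 produces continuous parameters, whereas Part 3 asks for locally Lipschitz ones. We do not determine which non-Lipschitz families occur.
\end{rmk}

We give two consequences in Section \ref{conseq}. Parts 1 and 2 are proved in Section \ref{shadowsect}, and the flows of Part 3 are built in Section \ref{constr}. Appendix \ref{appA} collects what we need about the obstacle problem, and Appendix \ref{appB} contains a comparison principle for \eqref{pot}.

\subsection{Symmetry and rigidity}\label{conseq}

\begin{cor}
Every Ricci flow from the Euclidean plane is invariant under some reflection. Every smooth Ricci flow starting from a flat cylinder $\R\times S^1$, complete or not, is rotationally symmetric.
\end{cor}

\begin{proof}
By Parts 1 and 2 of Theorem \ref{main}, a Euclidean isometry preserves the flow if and only if it preserves each $E(t)$. Every admissible family has an axis of symmetry, which gives the first claim. A flow on the cylinder lifts to a flow on $\C$ whose shadow is invariant under a nontrivial translation. That shadow is of type (S), and is invariant under all translations in the same direction.
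\end{proof}

\begin{cor}
Let $u$ be a Ricci flow from the Euclidean plane and let $t\in(0,T)$. Suppose that $\liminf_{|z|\to\infty}\psi(z,t)/|z|^2=0$ along each of three rays from the origin that do not lie in a common closed half-plane. Then $u\equiv1$ on $\C\times(0,t]$.
\end{cor}

\begin{proof}
If $E(t)\neq\C$, then by Appendix \ref{appA} the limit of $\lambda^{-2}h_{E(t)}(\lambda z)$ as $\lambda\to\infty$ is positive outside a closed half-plane. Since $\psi(t)\geq h_{E(t)}$, this contradicts the hypothesis. So $E(s)=\C$ for $s\leq t$, and Part 2 applies.
\end{proof}

Flows whose shadows are half-planes show that the condition on the rays cannot be weakened.

\section{The shadow of a Ricci flow}\label{shadowsect}

Throughout this section $u$ is a Ricci flow from the Euclidean plane, and $q:=-\log u$. We write $D_R$ for the disc of radius $R$ about the origin, $\jz=(1+|z|^2)^{1/2}$, and
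$$Nf(z)=\frac1{2\pi}\int\log|z-w|\,f(w)\,dw.$$
If $|f|\leq C\jz^{-2\gamma}$ with $\gamma>1$, then $Nf=\frac1{2\pi}(\int f)\log\jz+O(1)$.

\subsection{The potential}

\begin{lemma}\label{potlem}
We have $u\leq1$. The potential $\psi=\int_0^tq$ is finite, nonnegative and nondecreasing in $t$. It is continuous on $\C\times[0,T)$ with $\psi(0)=0$, and for $t>0$ it is a smooth solution of \eqref{pot}.
\end{lemma}

\begin{proof}
As in \cite{GT} and \cite[\S2]{T14}, we use an expanding hyperbolic metric on a subdomain as an upper barrier. The function $H=R^2(R^2+8t)/(R^2-|z|^2)^2\geq1$ solves \eqref{RF} on $D_R$ and blows up at $\partial D_R$. Kato's inequality gives $\partial_t(u-H)_+\leq\lap(\log u-\log H)_+$, and both positive parts have compact support in $D_R$. So $\int_{D_R}(u-H)_+$ is nonincreasing. It tends to zero as $t\downarrow0$, so $u\leq H$. Letting $R\to\infty$ gives $u\leq1$, that is, $q\geq0$.

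Suppose that $q(0,\cdot)$ is not integrable near $t=0$. Choose $0<s_j<t_j\to0$ with $\int_{s_j}^{t_j}q(0,t)\,dt=1$, and put $v_j(t)=\int_{s_j}^tq$ for $t\in[s_j,t_j]$. Then $v_j\geq0$ and $v_j(0,t)\leq1$. Also $\lap v_j=u(s_j)-u(t)$ is bounded, and tends to zero in $L^1_{loc}$ uniformly in $t$. By Harnack's inequality and elliptic estimates, any sequence of time slices, one from each $v_j$, subconverges in $C^1_{loc}$ to a nonnegative entire harmonic function, hence to a constant. Therefore $v_j(t_j)\to1$ and $\sup_t|\nabla v_j|\to0$ locally uniformly.

Take a cut-off function $\zeta\geq0$, not identically zero. Multiplying $\lap v_j$ by $\zeta\,\partial_tv_j=\zeta q$ and integrating over $\C\times[s_j,t_j]$ gives
\begin{align*}
\int\zeta u(s_j)v_j(t_j)-\iint\zeta qu
&=-\frac12\int\zeta|\nabla v_j(t_j)|^2-\iint q\,\nabla\zeta\cdot\nabla v_j\\
&\leq\sup_{\operatorname{supp}\zeta\times[s_j,t_j]}|\nabla v_j|\int|\nabla\zeta|\,v_j(t_j).
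\end{align*}
Since $qu=qe^{-q}\leq1$, the left-hand side tends to $\int\zeta>0$. The right-hand side tends to zero, a contradiction.

So $q(0,\cdot)$ is integrable. By Harnack's inequality again, $\int_s^tq$ converges locally uniformly as $s\downarrow0$, and the limit satisfies $\lap\psi=1-u$. Finally, as $t\downarrow0$ the function $\psi(t)$ converges locally uniformly to a nonnegative harmonic function vanishing at the origin, that is, to zero.
\end{proof}

\subsection{Extraction of a global solution}

Fix $t\in(0,T)$, and let $h_R$ solve \eqref{obs} in $D_R$ with boundary values $\psi(t)$. Since $\psi\geq0$ and $\lap\psi\leq1$, fact (O1) of Appendix \ref{appA} gives $h_R\leq\psi(t)$. It then shows that $h_R$ decreases as $R$ increases, and that $h_R$ lies above every global solution that lies below $\psi(t)$. Hence
$$h(t):=\lim_{R\to\infty}h_R$$
is \emph{the largest global solution below $\psi(t)$}. In particular it is nondecreasing in $t$. We set $h(0)=0$ and $E(t):=\{h(t)=0\}$.

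The set $E(t)$ has nonempty interior. Otherwise $\lap h(t)=1$, and $\psi(t)-h(t)$ would be a nonnegative function on $\C$ with Laplacian $-u<0$, contradicting Liouville's theorem. By Theorem \ref{sakai} and Lemma \ref{order}, the sets $E(t)$ therefore have one of the forms (E), (P), (S), with nonincreasing parameters. To finish Part 1 we must prove the asymptotics, the claims about area, and continuity of the parameters.

\subsection{Logarithmic barriers}

All of our upper bounds for potentials come from the following functions.

\begin{lemma}\label{barrier}
Suppose that $\rho\geq0$ is smooth with compact support, that $0<2\pi\mu<\int\rho$, that $\gamma>1$, and that $t_0<t_1$. Then there is a smooth function $B$ on $\C\times[t_0,t_1]$ with
\begin{equation}\label{Bineq}
\lap B<\rho-e^{-B_t}
\end{equation}
and $B=\big(\mu-2\gamma(t_1-t)\big)\log\jz+O(1)$, uniformly in $t$.
\end{lemma}

\begin{proof}
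Choose $\nu>0$ with $\int(\rho-\nu\jz^{-2\gamma})=2\pi\mu$, and $k$ with $e^{-k}<\nu$. Put
$$B=N(\rho-\nu\jz^{-2\gamma})-2\gamma(t_1-t)\log\jz+kt.$$
Then $e^{-B_t}=e^{-k}\jz^{-2\gamma}$, while $\lap B\leq\rho-\nu\jz^{-2\gamma}$ because $\log\jz$ is subharmonic.
\end{proof}

We are free to add a constant to $B$. The next lemma says that a piece of $E(t)$ of definite area keeps $\psi$ close to $h$, whatever happens at infinity.

\begin{lemma}\label{close}
Suppose that $t_1\in(0,T)$, and that $\rho$ is smooth and compactly supported with $0\leq\rho\leq1$ and $\int\rho>8\pi t_1$. Then there is $C=C(\rho,t_1)$ such that
$$\psi(z,t)\leq h(z,t)+4t\log\langle z-z_0\rangle+C\qquad\text{for all }z\in\C,$$
whenever $t\leq t_1$ and $z_0+\operatorname{supp}\rho$ lies in the interior of $E(t)$.
\end{lemma}

\begin{proof}
We may assume $z_0=0$. Lemma \ref{barrier} on $[0,t_1]$, with $\gamma=2$ and $\mu=4t_1$, gives $B=4t\log\jz+O(1)$, and we arrange that $B\geq0$. The functions $h_R$ defining $h(t)$ tend to zero uniformly near $\operatorname{supp}\rho$. By (O3) they vanish on $\operatorname{supp}\rho$ for large $R$, so $\lap h_R\leq1-\rho$. On $\partial D_R\times[0,t]$ we have $\psi\leq\psi(t)=h_R$, and also $\psi(0)=0$. Lemma \ref{comp} gives $\psi\leq h_R+B$ on $D_R\times[0,t]$. Now let $R\to\infty$.
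\end{proof}

If $E(t)=\C$, we can take $z_0=z$. For $s\leq t$ the subharmonic function $\psi(s)$ is then bounded, hence constant. Thus
\begin{equation}\label{static}
E(t)=\C\quad\Longrightarrow\quad u\equiv1\text{ on }\C\times(0,t].
\end{equation}

\subsection{Area, continuity, and a proof of Part 1}

\begin{lemma}\label{area}
For each $t$, the asymptotics in Part 1 hold and $\int u(t)=|E(t)|$. If $s<t$ and $E(s)$ is bounded, then $|E(s)|-|E(t)|\geq4\pi(t-s)$.
\end{lemma}

\begin{proof}
Put $E=E(t)$, $v=\psi(t)-h(t)\geq0$ and $f=\lap v=\one_E-u(t)$. The mean $\bar v(r)$ of $v$ over $\partial D_r$ satisfies $2\pi r\bar v'(r)=\int_{D_r}f$.

If $E$ is unbounded then it has infinite area, and Lemma \ref{close} gives $v=O(\log|z|)$. Hence $r\bar v'(r)$ cannot tend to infinity, and so $\int u(t)=\infty$.

Now let $E$ be an ellipse. Because $\bar v\geq0$, we have $f\in L^1\cap L^\infty$ and $\delta:=\int f\geq0$. Define
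$$P(z)=\frac1{2\pi}\int\big(\log|z-w|-\log\langle w\rangle\big)f(w)\,dw.$$
The kernel is at most $\log^-|z-w|+\log\jz+C$ in absolute value, and the first of these terms makes a bounded contribution. By dominated convergence, $P=\frac\delta{2\pi}\log|z|+o(\log|z|)$. The harmonic function $v-P$ is bounded below by $-C\log\jz-C$, so it is constant.

If $\delta>0$, let $h'$ be the global solution for the concentric homothetic ellipse of area $|E|-\delta/2$. By \eqref{logdiff} we have $h'\leq\psi(t)$ on all large circles, and so everywhere by (O1). This contradicts the maximality of $h(t)$. Hence $\delta=0$, which gives both $\int u(t)=|E|$ and $v=o(\log|z|)$.

For the last claim, put $\beta=(|E(s)|-|E(t)|)/(2\pi(t-s))$. By \eqref{logdiff} and Jensen's inequality,
$$|z|^{-\beta+o(1)}=\exp\Big(-\frac{\psi(t)-\psi(s)}{t-s}\Big)\leq\frac1{t-s}\int_s^tu.$$
The right-hand side has integral at most $|E(s)|$ over $\C$, so $\beta\geq2$.
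\end{proof}

\begin{lemma}\label{cts}
The parameters of $E(t)$ are continuous on $[0,T)$.
\end{lemma}

\begin{proof}
The one-sided limits $h(t\pm)$ are global solutions, and it suffices to show that they equal $h(t)$. Since $h(t)\leq h(t+)\leq\psi(t)$, maximality gives $h(t+)=h(t)$.

If $E(t)$ is unbounded, apply Lemma \ref{close} at times $s\uparrow t$, with a fixed $\rho$ supported inside $E(t)$. We find that $h(t)\leq\psi(t)\leq h(t-)+O(\log|z|)$, and so $h(t-)=h(t)$ by Lemma \ref{order}.

Suppose that $E(t)$ is an ellipse. Then $A(t-)<\infty$, since otherwise \eqref{static} would give $u(t)\equiv1$. Given $\mu$ with $0<2\pi\mu<A(t)$, choose $t_0<t$ so that
$$\frac{A(t_0)-A(t-)}{2\pi}<\mu-4(t-t_0).$$
Take a smooth compactly supported $\rho$ with $0\leq\rho\leq u(t_0)$ and $\int\rho>2\pi\mu$, so that $\lap\psi(t_0)\leq1-\rho$. Let $B\geq0$ come from Lemma \ref{barrier} on $[t_0,t]$ with $\gamma=2$. For any $s\in(t_0,t)$, throughout the time interval $[t_0,s]$ and for large $|z|$, we have
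$$\psi-\psi(t_0)\leq\psi(s)-\psi(t_0)\leq\Big(\frac{A(t_0)-A(t-)}{2\pi}+o(1)\Big)\log|z|\leq B.$$
By Lemma \ref{comp}, $\psi(s)\leq\psi(t_0)+B(s)$ on all of $\C$. Letting $s\uparrow t$ and then $|z|\to\infty$ gives $A(t_0)-A(t)\leq2\pi\mu$. As $\mu$ was arbitrary, $A(t-)=A(t)$.
\end{proof}

Thus $E(t)$ is admissible and has the stated properties. If $\tilde E(t)$ is another such family, then $h_{\tilde E(t)}\leq h(t)\leq\psi(t)$ by maximality, and Lemma \ref{order} gives $\tilde E(t)=E(t)$. This proves Part 1.

\subsection{The shadow determines the flow}

We now prove Part 2. The use of a subharmonic function built from time integrals of two solutions goes back to Herrero and Pierre \cite{HP}.

Suppose that $u_1$ and $u_2$ have the same shadow. Fix $t_1\in(0,T)$, and put
$$w=\psi_1-\psi_2,\qquad W(z)=\max_{0\leq t\leq t_1}w(z,t)\geq0.$$
Since $w_t=\log u_2-\log u_1$ and $\lap w=u_2-u_1$, for $t>0$ we have
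\begin{equation}\label{lin}
w_t=\alpha\lap w
\end{equation}
with $\alpha$ smooth and positive. If $W(z)>0$, then the maximum is attained at some $t>0$. There $w_t\geq0$, and hence $\lap w\geq0$. So at every point, the continuous function $W$ is touched from below by a smooth function whose Laplacian is nonnegative at that point. It follows that $W$ is subharmonic. We claim that it is constant.

Suppose first that $E(t_1)$ is unbounded. After a rotation, $E(t_1)-s\subset E(t_1)$ for all $s\geq0$. Choose $\rho$ as in Lemma \ref{close}, supported inside $E(t_1)$. Since $\psi_2\geq h$, that lemma gives
$$W(z)\leq4t_1\log\langle z+s\rangle+C\qquad\text{for all }s\geq0.$$
So $W$ grows at most logarithmically, and $W\leq C$ on the negative real axis. The maximum principle for $W-\ep\re z^{1/4}$ on the slit plane, with $\ep\downarrow0$, gives $W\leq C$ everywhere. Hence $W$ is constant.

Suppose instead that $E(t_1)$ is an ellipse. By \eqref{static} we may shift time so that $A(t)<\infty$ for all $t>0$. For small $\ep>0$ we have $A(\ep)>8\pi\ep$, so Lemma \ref{close} gives $w\leq4\ep\log\jz+C_\ep$ for $t\leq\ep$. Divide $[\ep,t_1]$ into finitely many intervals $[s_j,s_{j+1}]$ on which $A$ varies by at most $\ep$. On each of them,
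$$w\leq\psi_1(s_{j+1})-h(s_j)\leq\Big(\frac\ep{2\pi}+o(1)\Big)\log|z|.$$
Thus $W=o(\log|z|)$, and again $W$ is constant.

If this constant were positive, then $w$ would attain its maximum over $\C\times[0,t_1]$ at a positive time. By the strong maximum principle for \eqref{lin}, it would equal that maximum at all earlier positive times, contradicting $w(0)=0$. So $\psi_1\leq\psi_2$. Exchanging the two flows completes the proof of Part 2.

\section{Construction of the flows}\label{constr}

In this section we prove Part 3. Fix a family $E(t)$ as in its statement, and now let $h(t):=h_{E(t)}$, with $h(t)=0$ for $t<0$. A flow that is smooth up to $t=0$ with $u(0)\equiv1$ can be preceded smoothly by the static flow for any length of time. So for types (E) and (P) we may assume that the parameter is finite for all $t>0$.

\subsection{Definition of the approximating flows}

Let $\Omega_R=D_R$ for types (E) and (P), and $\Omega_R=\{|x|<R\}$ for type (S). Take $T_R<T$ with $T_R\to T$ as $R\to\infty$. Choose $\tau_R\in(0,1/R)$ so that $h(t)-h(t-\tau_R)\leq1/R$ on $\partial\Omega_R\times[0,T_R]$. Let $u_R=e^{-q_R}$ solve \eqref{RF} on $\Omega_R\times[0,T_R]$ with
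$$q_R(0)=0,\qquad q_R(t)=\frac{h(t)-h(t-\tau_R)}{\tau_R}\quad\text{on }\partial\Omega_R.$$
For type (S) we solve this as a problem in the variable $x$ alone. The boundary data are Lipschitz and nonnegative, and vanish for small $t$. Standard theory \cite{LSU} gives a bounded solution $q_R\geq0$, continuous up to the boundary and smooth in $\Omega_R\times[0,T_R]$.

The potential $\psi_R=\int_0^tq_R$ solves \eqref{pot}, and $h-1/R\leq\psi_R\leq h$ on $\partial\Omega_R$. By (O1), or its one-dimensional version,
\begin{equation}\label{lower}
\psi_R\geq h-1/R\qquad\text{on }\Omega_R\times[0,T_R].
\end{equation}

\subsection{\emph{A priori} estimates}

From now on $R$ is large, and constants do not depend on it.

\begin{lemma}\label{upper}
Let $t_1\in(0,T)$.
\begin{enumerate}
\item If $E(t_1)$ is unbounded, then $\psi_R(t)\leq h(t)+5t_1\log\jz+C$ for all $t\leq t_1$.
\item If $E(t_1)$ is bounded, then $\psi_R(t_1)\leq h(t_1)+\ep\log\jz+C_\ep$ for each $\ep>0$.
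\item For types (E) and (P), we have $\psi_R(z,t)\leq Ct$ whenever $E(t)$ contains the disc of radius $3\sqrt t$ about $z$. Here $C$ is universal.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we combine Lemmas \ref{barrier} and \ref{comp}, using a function $\rho$ with $0\leq\rho\leq1$.

For 1, take $\rho$ supported in $E(t_1)$, with $\gamma=2$ and $\mu=5t_1$. Then $B\to\infty$ as $|z|\to\infty$, uniformly on $[0,t_1]$, and we may assume $B\geq0$. Compare $\psi_R$ with $h(t)+B$ on $\Omega_R\times[0,t]$.

For 2, we may assume that $\ep$ is small. Take $\rho$ supported in $E(t_1)$, with $\mu=\ep$ and $\gamma=1+\ep/(2t_1)$. Then $B\geq-2(t_1-t)\log\jz-C$. Since $A(t)\geq A(t_1)+4\pi(t_1-t)$, formula \eqref{logdiff} gives
$$h(t)\leq h(t_1)-2(t_1-t)\log\jz+C\qquad\text{for }t\in[0,t_1].$$
After adding a constant to $B$ we therefore have $h(t)\leq h(t_1)+B(t)$. Compare $\psi_R$ with $h(t_1)+B$ on $\Omega_R\times[0,t_1]$.

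For 3, take $B\geq0$ on $\C\times[0,1]$, with $\gamma=2$, $\mu=4$ and $\rho$ supported in $D_3$. The function $\tilde B(w,s)=tB((w-z)/\sqrt t,s/t)$ satisfies \eqref{Bineq} for a rescaled $\rho$ supported in $E(t)$. Comparing $\psi_R$ with $h(t)+\tilde B$ on $\Omega_R\times[0,t]$ gives $\psi_R(z,t)\leq tB(0,1)$.
\end{proof}

These are bounds on the time integral of $q_R$. To stop the metric from degenerating we need a pointwise bound, and this is where the Lipschitz hypothesis is used. The test function below is of a kind familiar from K\"ahler--Ricci flow \cite{TZ}.

\begin{lemma}\label{qbound}
Suppose that on $[t_0,t_1]\subset[0,T)$ each parameter is either Lipschitz or identically infinite. Then $q_R$ is bounded on each compact subset of $\C\times(t_0,t_1]$, independently of $R$.
\end{lemma}

\begin{proof}
Let $L$ be a Lipschitz constant for the finite parameters. Let $E^*$ be obtained from $E(t_1)$ by decreasing each finite parameter by $\theta>0$, where $\theta$ is small enough that $E^*$ has interior. Define
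$$\phi=h_{E^*}+N(\rho-\nu\jz^{-4})=h_{E^*}+\mu\log\jz+O(1),$$
where $0\leq\rho\leq1$ is smooth with compact support in $E^*$, and $\nu>0$ is small enough that $\mu>0$. Then $\lap\phi\leq1-\nu\jz^{-4}$.

If $E^*$ is unbounded we choose $\rho$ so that $\mu>5t_1$, and use Part 1 of Lemma \ref{upper}. Otherwise we use Part 2 with $\ep<\mu$. In either case, since $\psi_R$ is nondecreasing in time, there is $\delta>0$ with $L\delta\leq\theta$ and
\begin{equation}\label{margin}
\psi_R-\phi\leq-8\delta\log\jz+C\qquad\text{on }\Omega_R\times[0,t_1].
\end{equation}

Fix $s\in(t_0,t_1)$. For $s\leq t\leq\min\{s+\delta,t_1\}$ consider
$$Z=(t-s)q_R+\psi_R-\phi.$$
It attains its maximum, because $\phi\to\infty$ at infinity. At $t=s$ we have $Z\leq C$ by \eqref{margin}.

Next consider $\partial\Omega_R$. Let $G(t)\geq0$ be minus the sum of the derivatives of $h$ with respect to its finite parameters, evaluated at time $t$. The function $h$ is convex and nonincreasing in these parameters (Appendix \ref{appA}). So once $\tau_R<s-t_0$, we have $q_R\leq LG(t)$ on $\partial\Omega_R$, and $h(t)+\theta G(t)\leq h_{E^*}$. Hence $Z\leq h_{E^*}-\phi\leq C$ on $\partial\Omega_R$.

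Suppose finally that the maximum is attained inside $\Omega_R$ with $t>s$. There $0\leq Z_t=2q_R+(t-s)\partial_tq_R$. Using $\lap q_R=e^{-q_R}\partial_tq_R$, we also have
$$\lap Z\geq e^{-q_R}\big((t-s)\partial_tq_R-1\big)+\nu\jz^{-4}$$
as distributions. The right-hand side is continuous, so it cannot be positive at the maximum. Therefore
$$\nu\jz^{-4}\leq(1+2q_R)e^{-q_R}\leq2e^{-q_R/2}$$
at that point. This gives $q_R\leq8\log\jz+C$ there, and then $Z\leq C$ by \eqref{margin}.

So $Z\leq C$ everywhere, and hence $(t-s)q_R\leq\phi+C$. Finitely many choices of $s$ cover any given compact set.
\end{proof}

\subsection{Extraction of a limit, and a proof of Part 3}

Suppose that a subsequence of $\psi_R$ converges to the potential $\psi$ of a Ricci flow from the Euclidean plane. Then \eqref{lower} and Lemma \ref{upper} show that $\psi$ has the asymptotics of Part 1 with respect to $E(t)$, so this family is its shadow. It remains to produce such a limit, smooth on $\C\times[0,T)$. The delicate times are those at which a parameter ceases to be infinite.

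\subsubsection{Ellipses and parabolas}

By Lemmas \ref{upper} and \ref{qbound} and parabolic regularity, a subsequence of $(u_R,\psi_R)$ converges smoothly locally on $\C\times(0,T)$ to a pair $(u,\psi)$ with $u>0$, $\psi_t=-\log u$ and $\lap\psi=1-u\geq0$. By Part 3 of Lemma \ref{upper}, $\psi(t)\to0$ locally uniformly as $t\downarrow0$. So $u(t)\to1$ in $L^1_{loc}$, and $u$ is a Ricci flow from the Euclidean plane with potential $\psi$.

To obtain smoothness at $t=0$ we use reflections. Let $\Pi$ be a half-plane $\{\pm y>\lambda\}$ with $\lambda\geq0$. For type (E) we also allow $\{\pm x>\lambda\}$ with $\lambda\geq0$, and for type (P) we also allow $\{x>\lambda\}$ with $\lambda\in\R$. Write $z^*$ for the reflection of $z$ in $\partial\Pi$. By Appendix \ref{appA}, $h(z^*,t)-h(z,t)$ is nonincreasing in $t$ for $z\in\Pi$. Fix $t_1$ with $|E(t_1)|>8\pi t_1$, and put
$$w(z,t)=\psi(z^*,t)-\psi(z,t),\qquad V(z)=\max_{0\leq s\leq t\leq t_1}\big(w(z,t)-w(z,s)\big)\geq0.$$
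Then $V=0$ on $\partial\Pi$, and $V=O(\log|z|)$ in $\Pi$ by Lemma \ref{close}.

The function $w$ satisfies an equation of the form \eqref{lin}. If $V(z)>0$, then a maximising pair has $s<t$ and $w_t(z,t)\geq0$, and either $s=0$ or $w_t(z,s)=0$. In both cases $\lap(w(t)-w(s))\geq0$ at $z$. So $V$ is subharmonic, just as $W$ was. By the Phragm\'en--Lindel\"of principle it vanishes in $\Pi$, which means that $u(z,t)\leq u(z^*,t)$ for $z\in\Pi$ and $t\leq t_1$.

Thus $u(t)$ is nonincreasing in $|y|$, and also in $|x|$ for type (E) or in $x$ for type (P). Each point $z$ is then a corner of a unit square on which $u(t)\leq u(z,t)\leq1$. Convergence in $L^1_{loc}$ now forces $u(t)\to1$ locally uniformly as $t\downarrow0$. So \eqref{RF} is locally uniformly parabolic up to $t=0$, and $u$ is smooth on $\C\times[0,T)$ by \cite{LSU}.

\subsubsection{Strips and half-planes}

Here the two edges may arrive at different times, and we use the classical change to mass coordinates. Put $m_R=x-\partial_x\psi_R$, so that $\partial_xm_R=u_R$ and $\partial_tm_R=\partial_x\log u_R$. The inverse function $x=X_R(m,t)$ satisfies
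$$\partial_mX_R=U_R:=1/u_R\geq1,\qquad\partial_tX_R=\partial_m\log U_R,\qquad X_R(m,0)=m.$$
In particular $U_R$ again solves \eqref{RF}, in the variable $m$, with $U_R(0)\equiv1$.

Fix $t_1<T$. By \eqref{lower} and Part 1 of Lemma \ref{upper}, for $t\leq t_1$, large $r$ and $R>2r$,
\begin{equation}\label{mean}
\frac1r\int_r^{2r}m_R\,dx=\frac1r\int_r^{2r}\min\{x,b(t)\}\,dx+O\Big(\frac{\log r}r\Big).
\end{equation}
The same holds on $[-2r,-r]$ with $\max\{x,-a(t)\}$. Let $I=(m_0,m_0+\pi\ell)$ have compact closure in $(-a(t_1),b(t_1))$. It follows that $U_R$ is defined on $\bar I\times[0,t_1]$ for large $R$. Comparison with an expanding hyperbolic metric, as in Lemma \ref{potlem}, gives
$$1\leq U_R\leq\frac{\ell^2+2t}{\ell^2\sin^2((m-m_0)/\ell)}\qquad\text{on }I\times[0,t_1].$$
Hence a subsequence of $X_R$ converges smoothly locally on $\{-a(t)<m<b(t),\ 0\leq t<T\}$ to a function $X$ with $\partial_mX\geq1$. The image $\mathcal O$ of the map $(m,t)\mapsto(X,t)$ is relatively open in $\R\times[0,T)$, and contains $\R\times\{0\}$. On $\mathcal O$, the functions $q_R=\log U_R$ are locally uniformly bounded.

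We claim that $\mathcal O$ contains every point $(x,t)$ with $0<t<T$. The time $t$ is the right endpoint of an interval to which Lemma \ref{qbound} applies. So $\partial_xm_R(\cdot,t)$ has a positive lower bound on $[x-1,x+1]$, independent of $R$. Together with \eqref{mean} and monotonicity in $x$, this keeps $m_R(x,t)$ in a compact subset of $(-a(t),b(t))$. Any limit point $m$ of these values satisfies $X(m,t)=x$, which proves the claim.

Thus $q_R$ is locally uniformly bounded on $\C\times[0,T)$. A subsequence of $u_R$ converges smoothly locally there to the required flow, and the proof of Theorem \ref{main} is complete.

\appendix

\section{The obstacle problem in the plane}\label{appA}

We use the following standard facts about \eqref{obs}; see \cite{caff}.
\begin{itemize}
\item[(O1)] On a disc there is a solution with any given smooth nonnegative boundary values. If $h$ is a solution, and $v\geq0$ is continuous with $\lap v\leq1$ and $h\leq v$ on the boundary, then $h\leq v$ inside. (Indeed, $h-v$ is subharmonic on $\{h>v\}$.)
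\item[(O2)] Locally bounded families of solutions are precompact in $C^1_{loc}$, and their limits are solutions. The set $\partial\{h>0\}$ has measure zero.
\item[(O3)] If $h(z)>0$, then $\sup h\geq r^2/4$ over any disc of radius $r$ about $z$ within the domain.
\end{itemize}

\begin{thm}[Sakai \cite{sakai}; see also \cite{EFW,SW}]\label{sakai}
If the zero set of a global solution on $\C$ has nonempty interior, then it is the plane, a half-plane, a strip, a solid ellipse or a solid parabola.
\end{thm}

Two global solutions with the same such zero set $E$ differ by a harmonic function vanishing on $E$, so they agree. They are given as follows.

For type (S), we have $h_E=\frac12(x-b)_+^2+\frac12(-x-a)_+^2$.

For type (P), write $\sqrt{z-c}=\xi+i\eta$ with $\xi\geq0$, so that $2\xi^2=|z-c|+x-c$ and $E=\{\xi\leq\sigma\}$. Then
$$h_E=2(\xi-\sigma)_+^2\big(\eta^2+\tfrac13\sigma^2+\tfrac23\sigma\xi\big).$$
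Indeed, this function is $C^1$, and outside $E$ it is positive and equals
\begin{equation}\label{parab}
\tfrac12y^2+\tfrac43\sigma\re(z-c)^{3/2}-2\sigma^2(x-c)+\tfrac23\sigma^4.
\end{equation}
In particular $-\partial_ch_E=2\sigma(\xi-\sigma)_+$.

For type (E), it is classical that $N\one_E=Q+k$ on $E$, where $k$ is a constant and $Q=(\kappa x^2+y^2)/(2\kappa+2)$. Then $h_E=Q+k-N\one_E$. To see that this is positive outside $E$, note that $z\cdot\nabla h_E-2h_E$ is continuous, zero on $E$, harmonic outside, and equal to $\frac A\pi\log|z|+O(1)$ at infinity. So it equals $\frac A\pi G_E$, where $G_E$ is the Green function of $\C\setminus E$ with pole at infinity, extended by zero. Hence $h_E/|z|^2$ increases along rays outside $E$. By scaling, we also get $-\partial_Ah_E=G_E/(2\pi)$. For two ellipses of the same family,
\begin{equation}\label{logdiff}
h_{E_2}-h_{E_1}=\frac{|E_1|-|E_2|}{2\pi}\log\jz+O(1),
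\end{equation}
uniformly while the areas stay in a compact subset of $(0,\infty)$.

These formulae show that $h_E$ is continuous and nonincreasing in its parameters, including at the value $\infty$, and convex in the finite ones. The level sets of $G_E$ are confocal ellipses, so $-\partial_Ah_E$ is nondecreasing in $|x|$ and $|y|$. Similarly, $-\partial_ch_E$ is nondecreasing in $x$ and $|y|$. The \emph{blow-down} $\lim_{\lambda\to\infty}\lambda^{-2}h_E(\lambda z)$ is $Q$ for an ellipse, $y^2/2$ for a parabola, $x^2/2$ for a strip, and $x_+^2/2$ for a half-plane $\{x\leq b\}$.

\begin{lemma}\label{order}
Let $h_1\leq h_2$ be global solutions whose zero sets $E_1\supset E_2$ have nonempty interior. Then after a rigid motion, $E_1$ and $E_2$ have the same form (E), (P) or (S), with the same $\kappa$ or $\sigma$. If $h_1\neq h_2$ and $E_1$ is unbounded, then $h_2-h_1$ grows at least like a positive multiple of $|z|^{1/2}$ along some ray.
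\end{lemma}

\begin{proof}
The case $E_1=\C$ is immediate.

If $E_1$ is an ellipse then so is $E_2$, and $h_2-h_1\geq0$ is a harmonic polynomial plus $O(\log|z|)$. The polynomial must be constant, so the two ellipses have the same centre and the same $Q$.

Suppose that $E_1$ is a parabola of the form (P). Then $E_2$ contains no line, so it is an ellipse or a parabola. The blow-down of $h_2$ is a quadratic form with Laplacian $1$ lying above $y^2/2$, so it equals $y^2/2$. Hence $E_2$ is a translate of a parabola of the form (P). By \eqref{parab}, along the rays $\arg z=0$ and $\arg z=2\pi/3$ respectively,
$$h_2-h_1=\pm\tfrac43(\sigma_2-\sigma_1)|z|^{3/2}+O(|z|).$$
So $\sigma_1=\sigma_2$. A translate of $E_1$ that lies inside $E_1$ must be a translate along the axis.

If $E_1$ is a vertical strip or half-plane, then the blow-down of $h_2$ is at least $\frac12$ at one of the points $\pm1$. This excludes ellipses. It also forces a parabola to have vertical axis, and such a parabola is not contained in $E_1$. So $E_2$ is a strip or half-plane inside $E_1$, and is therefore vertical.

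The last claim follows from the formula for type (S), and from $-\partial_ch_E=2\sigma(\xi-\sigma)_+$ for type (P).
\end{proof}

\section{Comparison principle}\label{appB}

\begin{lemma}\label{comp}
Let $\Omega\subset\C$ be open. Let $\psi$ be continuous on $\bar\Omega\times[t_0,t_1]$, and a smooth solution of $\lap\psi=1-e^{-\psi_t}$ on $\Omega\times(t_0,t_1]$. Suppose that $\rho$ is continuous, that $\phi\in C(\bar\Omega)$ satisfies $\lap\phi\leq1-\rho$ as a distribution, and that $B$ is smooth and satisfies \eqref{Bineq}. If $\psi\leq\phi+B$ at $t=t_0$, on $\partial\Omega\times[t_0,t_1]$, and outside a bounded set, then $\psi\leq\phi+B$ throughout.
\end{lemma}

\begin{proof}
Otherwise $\psi-\phi-B$ has a positive maximum at some $(z,t)\in\Omega\times(t_0,t_1]$, where $\psi_t\geq B_t$. At time $t$ we have
$$\lap(\psi-\phi-B)\geq\rho-e^{-\psi_t}-\lap B.$$
The right-hand side is continuous, and by \eqref{Bineq} it is positive at $z$. So $\psi-\phi-B$ is strictly subharmonic near its maximum, which is impossible.
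\end{proof}

\end{document}
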